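\documentclass{article}
\usepackage[pdftex]{hyperref}
\hypersetup{colorlinks=true, urlcolor=gray, linkcolor=red, citecolor=blue}
\usepackage{amsmath,amsfonts,amsthm,amssymb,xcolor}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\nklt}{Nklt}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}

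\title{On pluricanonical maps of varieties with large fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $X$ be a smooth projective $n$-fold of general type with generically large algebraic fundamental group. Koll\'ar proved that $|mK_{X}|$ is birational for $m\geq 10^{n}$, and J. A. Chen and Hacon predicted that a bound quadratic in $n$ should suffice. We show that $|mK_{X}|$ is birational for all $m\geq 4(n+1)^{7/4}+2$. The same bound holds for every big line bundle $L$ such that $L-K_{X}$ is pseudoeffective. The proof combines the growth of Seshadri constants on finite \'etale covers with an analogue of Minkowski's second theorem for log canonical centers through a very general point.
\end{abstract}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $X$ be a smooth complex projective variety of general type and of dimension $n\geq 1$. A basic question is how large $m$ has to be for the linear system $|mK_{X}|$ to be birational, that is, to define a map birational onto its image. By the work of Hacon-McKernan, Takayama and Tsuji \cite{HM, Tak, Tsu}, there is a bound depending only on $n$. By the examples of Esser, Totaro and Wang \cite{ETW}, any such bound is at least doubly exponential. J. Koll\'ar discovered that the situation improves under the following topological assumption.

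\begin{defn}\label{large}
A smooth projective variety $X$ has \emph{generically large algebraic fundamental group} if, for every positive dimensional irreducible subvariety $Z$ through a very general point of $X$, with normalization $\bar{Z}$, the image of $\pi^{alg}_{1}(\bar{Z})\rightarrow\pi^{alg}_{1}(X)$ is infinite.
\end{defn}

\begin{thm}[Koll\'ar \cite{Kol93, Kol95}]\label{Kollar}
Let $X$ be a smooth projective $n$-fold of general type. If $\pi_{1}^{alg}(X)$ is generically large, then $|mK_{X}|$ is birational for $m\geq 10^{n}$.
\end{thm}

In the introduction of \cite{CH}, J. A. Chen and C. D. Hacon recall this theorem and predict that $10^{n}$ can be replaced by a quadratic function of $n$. They prove a linear bound for varieties of maximal Albanese dimension. To our knowledge, no polynomial bound was known in the generality of Theorem \ref{Kollar}. Our main result is the following.

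\begin{thm}\label{first}
Let $X$ be a smooth projective $n$-fold of general type. If $\pi_{1}^{alg}(X)$ is generically large, then $|mK_{X}|$ is birational for every integer
\[
m\geq 4(n+1)^{7/4}+2.
\]
\end{thm}

Thus the prediction of Chen and Hacon holds, and the bound is in fact subquadratic. Theorem \ref{first} is the case $L=K_{X}$ of a statement about adjoint line bundles.

\begin{thm}\label{second}
Let $X$ be a smooth projective $n$-fold and let $L$ be a big line bundle such that $L-K_{X}$ is pseudoeffective. If $\pi_{1}^{alg}(X)$ is generically large, then $|mL|$ is birational for every integer $m\geq 4(n+1)^{7/4}+2$.
\end{thm}

\begin{rem}
Both theorems apply when the topological fundamental group is generically large and residually finite, since it then injects into $\pi_{1}^{alg}(X)$. No linear representation of the group is needed. We do not claim that the exponent $7/4$ is optimal, and we do not know whether there is a bound independent of $n$.
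\end{rem}

Theorem \ref{first} also controls the local positivity of the canonical model, whatever its Cartier index may be.

\begin{cor}\label{corollary}
Let $X$ be as in Theorem \ref{first} and let $X_{c}$ be its canonical model. At a general point $x\in X_{c}$, the Seshadri constant of $K_{X_{c}}$ satisfies
\[
\epsilon(K_{X_{c}};x)\geq \frac{1}{4(n+1)^{7/4}+3}.
\]
\end{cor}

Our last theorem is the tool which produces the exponent, and it involves no assumption on the fundamental group. It says that a linear system of large dimension has a log canonical center which is cheap for its codimension. For $d\geq 1$, set
\[
C_{d}:=\frac{(d+2)^{d+2}}{2\,(d+2)!}.
\]

\begin{thm}\label{third}
Let $Y$ be a smooth quasi-projective variety of dimension $d\geq 1$, let $\Sigma\subset Y$ be a countable union of proper closed subsets, and let $V\subset H^{0}(Y,\cO_{Y})$ be a finite dimensional space of functions without common zeros. Let $0<\gamma_{1}<\dots<\gamma_{d}<1$ be rational numbers such that
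\[
\gamma_{1}\cdots\gamma_{d}\cdot\dim V>C_{d}\,(1+\gamma_{d})^{d+2}.
\]
Then there exist $c\in\{1,\dots,d\}$, a point $x\in Y\setminus\Sigma$ and a divisor
\[
G=\sum q_{i}\dv(s_{i}),\qquad 0\neq s_{i}\in V,\quad q_{i}\in\Q_{\geq 0},\quad \sum q_{i}\leq\gamma_{c},
\]
such that $(Y,G)$ is log canonical at $x$ and has a log canonical center of codimension $c$ through $x$.
\end{thm}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Motivations and preliminaries}\label{preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%

Polynomial bounds were known in two special situations. If $X$ has maximal Albanese dimension, Chen and Hacon \cite{CH} obtained the bound $5n+1$, and Jiang, Lahoz and Tirabassi \cite{JLT} later showed that $|3K_{X}|$ is birational. These arguments depend on the geometry of abelian varieties. If $K_{X}$ is nef, the method of Angehrn and Siu \cite{AS} gives a quadratic bound with no topological hypothesis. Han \cite{Han} has recently made this linear, for varieties whose canonical divisor is nef, big and Cartier. Such results, as well as the recent proof of Fujita's freeness conjecture \cite{OAI}, use that an ample Cartier divisor has degree at least one on every subvariety. On a canonical model of large index there is no such bound. Our substitute comes from the following theorem.

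\begin{thm}[G. Di Cerbo-L. F. Di Cerbo, Theorem 1.3 in \cite{DD}]\label{DiCerbo}
Suppose that the condition in Definition \ref{large} holds for all positive dimensional irreducible $Z\subseteq X$, and let $H$ be ample. Then $\inf_{x'}\epsilon(p^{*}H;x')$ is unbounded as $p:X'\rightarrow X$ ranges over the finite \'etale covers.
\end{thm}

Here $\epsilon(H;x)$ is the infimum of $H\cdot C/\mult_{x}C$ over the curves $C$ through $x$. The idea of \cite{DD} is that a subvariety of a high cover cannot fit in an embedded ball, and must therefore have large degree. We use a pointwise form of this idea in three ways. First, as in \cite{Kol93}, it produces adjoint sections which do not vanish on a given log canonical center. Second, it converts one such section into a lower bound $d!$ for the volume of a $d$-dimensional center. Third, through the trace map, it reduces the separation of two points to the construction of a single isolated center. The last reduction leaves us free to choose a new very general point each time we cut down a center, which is what Theorem \ref{third} requires.

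Several other ideas are borrowed. \'Etale covers were used to bound volumes from below by Pardini \cite{Par}, and then by Barja \cite{Bar} and Zhang \cite{Zha}, in the case of maximal Albanese dimension. We count sections by leading monomials as in the theory of Okounkov bodies \cite{LM}. Our traces are the finite version of the Poincar\'e series of \cite{Kol95}. Cutting down centers goes back to \cite{AS}, and doing so at general points to \cite{HM, Tak, Tsu}.

In the proof of Theorem \ref{third} we minimize a convex function of the vanishing orders of a basis, and we exploit the uniqueness of the minimizer. This is modeled on Kempf's optimal destabilization \cite{Kem} and on its counterparts in K-stability \cite{BJ, XZ}. As we understand it, a minimization over bases is also used in \cite{OAI}. Differentiating with respect to a very general point is the method of Ein, K\"uchle and Lazarsfeld \cite{EKL}. Ambro and Ito \cite{AI} used it to prove a different analogue of Minkowski's second theorem, for base loci.

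For multiplier ideals we follow \cite{Laz}. We write $\nklt(\Delta)$ for the zero set of the multiplier ideal $\cJ(\Delta)$, and $A(w)$ for the log discrepancy of a valuation $w$ over a smooth variety. If $W\subseteq X$ is a closed subset and $M$ is a line bundle, $H^{0}(X|W,M)$ is the image of $H^{0}(X,M)\rightarrow H^{0}(W,M|_{W})$, and $h^{0}(X|W,M)$ is its dimension.

The paper is organized as follows. In Section \ref{proofs} we deduce Theorems \ref{first} and \ref{second} from Theorem \ref{third}. Section \ref{systems} is independent of Section \ref{proofs} and contains the proof of Theorem \ref{third}.

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of the main results}\label{proofs}
%%%%%%%%%%%%%%%%%%%%%%%%%%

We first record two standard consequences of Nadel vanishing.

\begin{lem}\label{Nadel}
Let $M$ be a line bundle on a smooth projective $n$-fold $X$, and let $\Delta$ be an effective $\Q$-divisor such that $H=M-K_{X}-\Delta$ is ample. Let $x_{1},\dots,x_{r}$ be distinct points.
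\begin{itemize}
\item[(a)] If the $x_{i}$ are isolated points of $\nklt(\Delta)$, then $H^{0}(X,M)$ surjects onto $\bigoplus M|_{x_{i}}$.
\item[(b)] If $x_{i}\notin\nklt(\Delta)$ and $\epsilon(H;x_{i})>rn$ for all $i$, then $H^{0}(X,M\otimes\cJ(\Delta))$ surjects onto $\bigoplus M|_{x_{i}}$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) follows from $H^{1}(X,M\otimes\cJ(\Delta))=0$. In (b), the divisor $H-n\sum E_{i}$ is nef and big on the blow-up of the $x_{i}$. Hence $H^{1}(X,M\otimes\cJ')=0$, where $\cJ'=\cJ(\Delta;\prod\mathfrak m_{x_{i}}^{n})$. This ideal vanishes at each $x_{i}$ and equals $\cJ(\Delta)$ elsewhere.
\end{proof}

We also need the following special case of the main result of \cite{ELN}, see Theorem 3.2 in \cite{DD}.

\begin{thm}[Ein-Lazarsfeld-Nakamaye]\label{ELN}
Given $n$ and $s$, there is a constant $C(n,s)$ with the following property. Let $M$ be an ample and globally generated line bundle on a smooth projective $n$-fold $X$, with $M-K_{X}$ nef. If $M^{\dim Z}\cdot Z>C(n,s)$ for every positive dimensional irreducible $Z\subseteq X$ through $x$, then $|K_{X}+M|$ separates $s$-jets at $x$.
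\end{thm}

For the rest of this section, $X$ and $L$ are as in Theorem \ref{second}. Fix a decomposition $k_{0}L\sim P+F$ with $P$ very ample and $F$ effective. For each rational $a>1$ the divisor $aL-K_{X}$ is big, and we fix a decomposition
\[
aL-K_{X}\sim_{\Q}H_{a}+F_{a}
\]
with $H_{a}$ ample and $F_{a}$ effective. Let $\Sigma\subset X$ be a countable union of proper closed subsets which contains $F$ and all the $F_{a}$, and outside of which the condition in Definition \ref{large} holds.

The next proposition is the pointwise form of Theorem \ref{DiCerbo}. Its proof is the one in \cite{DD}.

\begin{prop}\label{covering}
Let $x\in X\setminus\Sigma$, let $H$ be an ample $\Q$-divisor and let $N>0$. There is a finite \'etale cover $p:X'\rightarrow X$ such that $\epsilon(p^{*}H;x')>N$ for all $x'\in p^{-1}(x)$.
\end{prop}

\begin{proof}
Choose $a$ such that $aH$ is integral, $M=aH-K_{X}$ is very ample and $M-K_{X}$ is nef. Fix a K\"ahler metric in $c_{1}(M)$. Let $p_{k}:X_{k}\rightarrow X$ be a cofinal tower of finite Galois covers, and let $\hat{X}$ be the cover given by the intersection of the corresponding subgroups. Fix $\hat{x}\in\hat{X}$ over $x$, with images $x_{k}\in X_{k}$.

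Let $R>0$. By proper discontinuity, the ball $B(\hat{x};R)$ maps isomorphically onto $B(x_{k};R)$ for $k\gg0$. Let $Z\subseteq X_{k}$ be irreducible, of positive dimension, and containing $x_{k}$. If $Z$ were contained in $B(x_{k};R)$, it would lift to $\hat{X}$. The fundamental group of the normalization of $p_{k}(Z)$ would then have finite image in $\pi_{1}^{alg}(X)$, contradicting $x\notin\Sigma$. So $Z$ meets every sphere of radius less than $R$ centered at $x_{k}$.

By Lelong's inequality and the compactness of $X$, the volume of $Z$ in a unit ball centered on $Z$ is bounded below by a positive constant independent of $k$ and $Z$. Hence the degrees $(p_{k}^{*}M)^{\dim Z}\cdot Z$ tend to infinity with $k$, uniformly in $Z$. Take $s>aN$. By Theorem \ref{ELN}, the system $|ap_{k}^{*}H|$ separates $s$-jets at $x_{k}$ for $k\gg0$, so that $\epsilon(p_{k}^{*}H;x_{k})\geq s/a$. The Galois group is transitive on the fiber over $x$, and the claim follows.
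\end{proof}

\begin{defn}
Let $t\geq0$. An irreducible subvariety $W\not\subset\Sigma$ is a \emph{$t$-center} if either $W=X$, or $W$ is an irreducible component of $\nklt(D)$ for some effective $\Q$-divisor $D\sim_{\Q}t'L$ with $t'\leq t$.
\end{defn}

After scaling $D$ down, we may and do assume that $(X,D)$ is log canonical at the generic point of $W$. We now use covers to show that centers carry many sections.

\begin{prop}\label{volume}
If $W$ is a $t$-center of dimension $d\geq1$, then
\[
\limsup_{k\rightarrow\infty}\frac{h^{0}(X|W,kL)}{k^{d}}\geq\frac{1}{(t+2)^{d}}.
\]
\end{prop}

\begin{proof}
Set $m=\lfloor t\rfloor+2$, so that $t+1<m\leq t+2$.

\emph{Step 1.} Assume $W\neq X$. We construct effective $\Q$-divisors $\Delta_{-}$ and $\Delta_{+}$ with $mL-K_{X}-\Delta_{\pm}$ ample, whose multiplier ideals satisfy
\begin{equation}\label{jump}
\cJ_{-}\not\subset I_{W},\qquad \cJ_{+}=\cJ_{-}\cap I_{W}.
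\end{equation}
This is the usual tie breaking. Let $a=m-t'>1$ and $\Delta=D+F_{a}$. Then $mL-K_{X}-\Delta\sim_{\Q}H_{a}$, and $\Delta=D$ near the generic point of $W$. Let $\mu$ be a projective log resolution of $\Delta$, with normal crossing divisor $\sum E_{j}$. Choose $R=\sum r_{j}E_{j}$, with all $r_{j}>0$ rational, such that $\mu^{*}H_{a}-R$ is ample. For small rational $\eta>0$, take an effective $\Gamma\sim_{\Q}\eta H_{a}$ with $\mu^{*}\Gamma=\eta R+\Gamma'$, where $\Gamma'$ is general and has coefficients less than one. After perturbing the $r_{j}$, for each $\theta\in(0,1]$ at most one component of $\theta\mu^{*}(\Delta+\Gamma)$ has an integer coefficient.

Let $\theta_{0}\leq1$ be the log canonical threshold of $\Delta+\Gamma$ at the generic point of $W$. If $\eta$ is small, then $\theta_{0}$ is close to $1$, and the divisor $E_{j}$ computing it is a log canonical place of $\Delta$. Hence $\mu(E_{j})=W$. Put $\Delta_{+}=\theta_{0}(\Delta+\Gamma)$ and $\Delta_{-}=\theta(\Delta+\Gamma)$, with $\theta$ slightly smaller than $\theta_{0}$. Then $\lfloor\mu^{*}\Delta_{+}\rfloor-\lfloor\mu^{*}\Delta_{-}\rfloor=E_{j}$, which gives \eqref{jump}. The ampleness holds because $\Delta_{\pm}$ are numerically close to $\Delta$.

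If $W=X$, we take $\Delta_{-}=F_{m}$ and $\cJ_{+}=0$, and \eqref{jump} still holds.

\emph{Step 2.} We claim that every finite \'etale cover $p:X'\rightarrow X$ satisfies
\begin{equation}\label{many}
h^{0}(X'|p^{-1}W,\,mp^{*}L)\geq\deg p.
\end{equation}
By Nadel vanishing, the sheaves $p^{*}(mL\otimes\cJ_{\pm})$ have no higher cohomology. By \eqref{jump}, the sections of $p^{*}(mL\otimes\cJ_{-})$ therefore restrict on $p^{-1}W$ to a space of dimension $\nu\deg p$, where
\[
\nu=\chi(X,mL\otimes\cJ_{-})-\chi(X,mL\otimes\cJ_{+})
\]
is an integer independent of $p$. Fix a smooth point $x$ of $W$ outside $\Sigma\cup\nklt(\Delta_{-})$. By Proposition \ref{covering} and Lemma \ref{Nadel}(b), on some cover there is a section of $p^{*}(mL\otimes\cJ_{-})$ which does not vanish at a point over $x$. Hence $\nu\geq1$, and \eqref{many} follows.

\emph{Step 3.} Fix a rational $\delta>0$. By Proposition \ref{covering}, choose $p$, of degree $e$, such that $\epsilon(\delta p^{*}P;x')>d$ at all points over $x$. Let $W_{1},\dots,W_{r}$ be the irreducible components of $p^{-1}W$. On each $W_{i}$ choose a point $x_{i}$ over $x$ and local coordinates there. The \emph{leading term} of a nonzero section on $p^{-1}W$ is the pair $(i,\alpha)$ defined as follows: $W_{i}$ is the first component on which the section is not identically zero, and $\alpha\in\N^{d}$ is the smallest exponent, in the graded lexicographic order, of its Taylor series at $x_{i}$.

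By \eqref{many}, there are $e$ sections $\sigma$ of $mp^{*}L$ with distinct leading terms. For $k$ large and divisible, $k\delta p^{*}P$ separates $dk$-jets at each $x_{i}$, see Theorem 5.1.17 in \cite{Laz}. If $\sigma$ has leading term $(i,\alpha)$, then multiplying $\sigma^{k}$ by sections of $k\delta p^{*}P$ we obtain all the leading terms
\[
(i,k\alpha+\beta),\qquad \beta\in\{0,\dots,k-1\}^{d}.
\]
These $ek^{d}$ pairs are distinct, so
\[
h^{0}\big(X'|p^{-1}W,\,p^{*}(kmL+k\delta P)\big)\geq ek^{d}.
\]

For some $q$ independent of $k$, there is a map $p_{*}\cO_{X'}\rightarrow\cO_{X}(qP)^{\oplus e}$ which is an isomorphism at $x$. It shows that the left hand side is at most
\[
e\cdot h^{0}\big(X|W,\,kmL+(k\delta+q)P\big).
\]
Since $k_{0}L\sim P+F$ and $W\not\subset F$, we conclude that
\[
h^{0}\big(X|W,\,(km+k_{0}k\delta+k_{0}q)L\big)\geq k^{d}.
\]
The upper limit in the statement is thus at least $(m+k_{0}\delta)^{-d}$. Now let $\delta\rightarrow0$.
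\end{proof}

Next, we show that a center constructed at a general point of $W$ can be lifted to $X$ with an arbitrarily small loss.

\begin{lem}\label{lifting}
Let $W$ be a $t$-center of dimension $d\geq1$. There is a smooth dense open subset $W_{0}\subseteq W$, on which $L$ is trivial, with the following property. Let $G=\sum q_{i}\dv(s_{i})$, with $q_{i}\in\Q_{\geq0}$ and $0\neq s_{i}\in H^{0}(X|W,kL)$. Suppose that $(W_{0},G)$ is log canonical at a point $x\in W_{0}\setminus\Sigma$, and let $Z\subsetneq W$ be the closure of a log canonical center through $x$. Then $Z$ is a $t''$-center for every $t''>t+k\sum q_{i}$.
\end{lem}

\begin{proof}
We assume $W\neq X$. If $W=X$, the same proof works with $D=0$ and $I_{W}=0$, omitting the divisor $E$ below.

Choose an open set $U\subset X\setminus F$ meeting $W$ such that $L|_{U}$ is trivial, $W_{0}=W\cap U$ is smooth, $(U,D)$ is log canonical, and there is a morphism $\rho:U\rightarrow\C^{d}$ which is \'etale on $W_{0}$. Let $\mu:\tilde{U}\rightarrow U$ be a log resolution of $D$. By generic smoothness we can shrink $U$ so that $\tilde{U}$ and all the strata of the normal crossing divisor are smooth over $\C^{d}$. Let $E\subset\tilde{U}$ be a log canonical place of $D$ with $\mu(E)=W_{0}$.

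Given $G$ and $Z$, lift the $s_{i}$ to $X$. Since $U\cap F=\emptyset$, we can choose $l$ such that $klL\otimes I_{W}$ and $lL\otimes I_{Z}$ are generated on $U$ by global sections. Let $\mathfrak b_{i}$ be the base ideal of the linear system spanned by $s_{i}^{l}$ and $H^{0}(X,klL\otimes I_{W})$. Let $\mathfrak c$ be the base ideal of $H^{0}(X,lL\otimes I_{Z})$. For rational $0<\delta\ll\eta\ll1$, consider
\[
\cJ=\cJ\Big((1-\delta)D;\ \mathfrak c^{\eta}\prod\mathfrak b_{i}^{(1-\delta)q_{i}/l}\Big).
\]
Averaging many general members of these linear systems, we see that $\cJ$ is the multiplier ideal of an effective divisor $\Q$-linearly equivalent to $t_{1}L$, with $t_{1}\leq t+k\sum q_{i}+\eta l$. It remains to check that the zero set of $\cJ$ is $Z$ near $x$.

In an analytic neighborhood of $x$, we regard $\rho$ as a retraction onto $W$. There
\[
\mathfrak b_{i}=\big((s_{i}\circ\rho)^{l}\big)+I_{W},\qquad \mathfrak c=I_{Z}.
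\]
Above this neighborhood, $\tilde{U}$ has local coordinates $(z,y)$ in which $z=\rho\circ\mu$ and the normal crossing divisor is a union of hyperplanes $\{y_{j}=0\}$. The coefficients of $(1-\delta)\mu^{*}D-K_{\tilde{U}/U}$ are less than one. Moreover, $\prod|s_{i}(z)|^{-2(1-\delta)q_{i}}$ is integrable on $W$ near $x$. By Fubini's theorem, $\cJ$ is trivial near $x$ outside $Z$.

Conversely, let $v$ be the order of vanishing along a log canonical place of $(W_{0},G)$ with center $Z$. Take coordinates as above at a point of $E=\{y_{1}=0\}$ lying over $x$ and on no other component. Extend $v$ to a valuation $w$ by giving $y_{1}$ a large weight $b$ and the other $y_{j}$ weight zero. For $b$ large, independently of $\delta$ and $\eta$, we have
\[
A(w)=A(v)+bA(E),\quad w(D)\geq bA(E),\quad w(\mathfrak b_{i})\geq l\,v(s_{i}),\quad w(\mathfrak c)\geq1.
\]
Since $\sum q_{i}v(s_{i})=A(v)$, the value of $w$ on the data defining $\cJ$ is at least $(1-\delta)A(w)+\eta>A(w)$. Thus $\cJ$ vanishes along $Z$.
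\end{proof}

The exponent $7/4$ enters through an elementary inequality.

\begin{lem}\label{numerical}
For every $d\geq1$ we have $\displaystyle\prod_{j=1}^{d}\Big(\Big(\frac{d+1}{j}\Big)^{7/4}-1\Big)>C_{d}$.
\end{lem}

\begin{proof}
For $y>1$ the function $a\mapsto\log(y^{a}-1)$ is concave. Comparing $a=1$, $7/4$ and $2$ gives $y^{7/4}-1\geq(y-1)(y+1)^{3/4}$. For $y_{j}=(d+1)/j$ we have
\[
\prod(y_{j}-1)=1,\qquad \prod(y_{j}+1)=\binom{2d+1}{d}.
\]
So it suffices to prove that $\binom{2d+1}{d}^{3/4}>C_{d}$. For $d=1$ this reads $3^{3/4}>9/4$, which is true. Put $k=d+2\geq3$. When $d$ increases by one, the logarithm of the left hand side increases by
\[
\frac34\log\Big(4-\frac{2}{k}\Big)\geq\frac32\log2-\frac{3}{4(2k-1)}\geq\frac32\log2-\frac1{2k}.
\]
The logarithm of $C_{d}$ increases by $k\log(1+\frac1k)\leq1-\frac1{2k}+\frac1{3k^{2}}$. Since $\frac32\log2>1+\frac1{27}$, the lemma follows by induction.
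\end{proof}

\begin{prop}\label{point}
Some point of $X\setminus\Sigma$ is a $t$-center with $t+2=2(n+1)^{7/4}$.
\end{prop}

\begin{proof}
For $0\leq d\leq n$, set
\[
\tau_{d}=2\Big(\frac{n+1}{d+1}\Big)^{7/4}.
\]
The variety $X$ is a $(\tau_{n}-2)$-center. It is enough to show that a $(\tau_{d}-2)$-center $W$ of dimension $d\geq1$ contains a $(\tau_{d-c}-2)$-center of dimension $d-c$, for some $c\geq1$.

By Lemma \ref{numerical}, we have $\prod_{c=1}^{d}(\tau_{d-c}-\tau_{d})>C_{d}\tau_{d}^{d}$. Choose rational numbers $0<\beta_{1}<\dots<\beta_{d}$ such that
\[
\beta_{c}<\tau_{d-c}-\tau_{d},\qquad \beta_{1}\cdots\beta_{d}>C_{d}\tau_{d}^{d}.
\]
By Proposition \ref{volume}, for a suitable large $k$ the space $V=H^{0}(X|W,kL)$ and the numbers $\gamma_{c}=\beta_{c}/k$ satisfy the hypothesis of Theorem \ref{third}. We apply that theorem on the complement in $W_{0}$ of the base locus of $V$. It gives a log canonical center of some codimension $c\geq1$ through a point outside $\Sigma$, with $k\sum q_{i}\leq\beta_{c}$. By Lemma \ref{lifting}, its closure is a $(\tau_{d-c}-2)$-center.
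\end{proof}

It remains to pass from one point to two. For this we use a cover once more.

\begin{proof}[Proof of Theorems \ref{first} and \ref{second}]
Let $x_{0}$ and $t$ be given by Proposition \ref{point}, and let $D\sim_{\Q}t'L$ be the corresponding divisor. Put $m_{1}=\lfloor t\rfloor+2$. If $m\geq4(n+1)^{7/4}+2$, we can write $m=2m_{1}+m_{2}$ with $m_{2}\geq2$.

By Proposition \ref{covering}, there is a cover $p:X'\rightarrow X$, of degree $e$, such that $\epsilon(p^{*}H_{m_{2}};x')>2n$ at some point. Ampleness is an open condition in the family of blow-ups of $X'$ at one point, so this inequality holds on a dense Zariski open set. We can therefore find a dense open set $U\subseteq X$ such that:
\begin{itemize}
\item[(i)] $H^{0}(X',m_{2}p^{*}L)$ separates any two points of $p^{-1}(U)$;
\item[(ii)] for each $x\in U$, the space $H^{0}(X',m_{1}p^{*}L)$ surjects onto the sum of the fibers at the $e$ points of $p^{-1}(x)$.
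\end{itemize}
Indeed, (i) is Lemma \ref{Nadel}(b) for $\Delta=p^{*}F_{m_{2}}$. Condition (ii) is open in $x$, and it holds at $x_{0}$ by Lemma \ref{Nadel}(a) for $\Delta=p^{*}(D+F_{m_{1}-t'})$.

Let $x\neq y$ be points of $U$, and trivialize $L$ at both. For $h\in H^{0}(X',m_{2}p^{*}L)$, define a bilinear form on $H^{0}(X',m_{1}p^{*}L)$ by
\[
B^{h}_{x}(f,g)=\sum_{x'\in p^{-1}(x)}f(x')g(x')h(x').
\]
This is the value at $x$ of the section $\tr(fgh)\in H^{0}(X,mL)$. By (ii), the rank of $B_{x}^{h}$ is the number of points of $p^{-1}(x)$ at which $h$ does not vanish. The same holds for $y$.

Suppose that $H^{0}(X,mL)$ does not surject onto $mL|_{x}\oplus mL|_{y}$. Then there is a pair $(a,b)\neq(0,0)$ such that $aB_{x}^{h}=bB_{y}^{h}$ for all $h$. For general $h$ both forms have rank $e$, so $ab\neq0$. Hence the two forms have the same rank for every $h$. But by (i) there is an $h$ vanishing at exactly one point of $p^{-1}(x)\cup p^{-1}(y)$, and then the ranks are $e-1$ and $e$. This contradiction shows that $|mL|$ separates any two points of $U$, so it is birational.
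\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
Let $m=\lceil4(n+1)^{7/4}\rceil+2$. By Theorem \ref{first}, the system $|mK_{X_{c}}|$ embeds a smooth neighborhood of a general point $x$. Given an irreducible curve $C$ through $x$, some member passes through $x$ and does not contain $C$. Thus $mK_{X_{c}}\cdot C\geq\mult_{x}C$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The case of an arbitrary linear system}\label{systems}
%%%%%%%%%%%%%%%%%%%%%%%%%%

This section is devoted to Theorem \ref{third}. We keep its notation and put $N=\dim V$. We attach to $V$ a function $Q(\gamma)$ which starts at $N$ and is at most of order $\gamma^{-d}$. We then show that $Q$ can decay only as fast as the codimension of a log canonical center allows.

By a \emph{valuation at $x\in Y$} we mean a quasi-monomial valuation $w$, possibly trivial, whose center contains $x$. Concretely, there are a proper birational morphism $\pi:\tilde{Y}\rightarrow Y$ with $\tilde{Y}$ smooth, and coordinates $y_{1},\dots,y_{d}$ at a point over $x$, such that $w$ is monomial with weights $b_{j}\geq0$ and the Jacobian of $\pi$ is a unit times $\prod y_{j}^{k_{j}}$. Then $A(w)=\sum b_{j}(k_{j}+1)$.

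For a basis $s=(s_{1},\dots,s_{N})$ of $V$, let $\cC(x,s)$ be the set of $(\lambda,r)\in\R^{N}\times\R$ for which some valuation $w$ at $x$ satisfies
\[
w(s_{i})\geq\lambda_{i}\ \text{ for all }i,\qquad A(w)\leq r.
\]
It suffices to consider valuations which are monomial on one fixed log resolution of $\dv(s_{1}\cdots s_{N})$. Indeed, the retraction to such valuations preserves the $w(s_{i})$ and does not increase $A$, see \cite{JM}. In particular, $\cC(x,s)$ is a finite union of rational polyhedral cones.

\begin{lem}\label{generic}
Only finitely many sets $\cC(x,s)$ occur. Moreover, there is a dense Zariski open set $Y_{0}\subseteq Y$ with the following property. If $\cC=\cC(x,s)$ with $x\in Y_{0}$, then near any point of $Y_{0}$ there is a holomorphic family of bases $z\mapsto s^{z}$ such that $\cC(z,s^{z})=\cC$ for all $z$.
\end{lem}

\begin{proof}
Let $\mathcal B$ be the variety of bases of $V$. By generic smoothness and noetherian induction, $\mathcal B$ is a finite union of locally closed subsets over each of which the divisors $\dv(s_{1}\cdots s_{N})$ have a simultaneous log resolution. There $\cC(x,s)$ depends only on which intersections of components of the normal crossing divisor meet the fiber over $(x,s)$. Hence $Y\times\mathcal B$ is a finite union of smooth irreducible locally closed subsets on which $\cC$ is constant. Choose $Y_{0}$ disjoint from the images of the pieces which do not dominate $Y$. Shrink it so that, for each of the other pieces, it lies in the image of the locus where the projection to $Y$ is a submersion. Local sections of these projections give the families.
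\end{proof}

Let $0<\gamma<1$. We say that $u\in\R^{N}$ is \emph{$\gamma$-admissible for $(x,s)$} if some valuation $w$ at $x$ satisfies
\begin{equation}\label{admissible}
u_{i}+w(s_{i})\geq1+\frac{A(w)}{\gamma}\qquad\text{for all }i.
\end{equation}
For $x\in Y_{0}$, define
\[
Q(\gamma):=\min\Big\{\|u\|^{2}=\sum u_{i}^{2}\ \Big|\ u\text{ is $\gamma$-admissible for $(x,s)$, for some basis }s\Big\}.
\]
By Lemma \ref{generic}, the minimum is attained and does not depend on $x\in Y_{0}$. We write $a_{+}=\max\{a,0\}$.

\begin{lem}\label{bounds}
We have $Q(\gamma)\leq N$, with equality for small $\gamma$. Moreover,
\[
Q(\gamma)\leq C_{d}(1+\gamma)^{d+2}\gamma^{-d}.
\]
\end{lem}

\begin{proof}
The trivial valuation gives $Q\leq N$. Let $M\geq1$ bound the orders of vanishing at $x$ of the nonzero elements of $V$. Then $w(s_{i})\leq MA(w)$ for all valuations at $x$, so \eqref{admissible} forces $u_{i}\geq1$ when $\gamma\leq1/M$.

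For the last inequality, take $w=\frac{\gamma}{2}\ord_{x}$, so that $A(w)=\gamma d/2$. Choose a basis whose leading exponents at $x$, for the graded lexicographic order, are distinct. With $T=(1+\gamma)(d+2)/2$, we obtain
\begin{align*}
Q(\gamma)&\leq\sum_{\alpha\in\N^{d}}\Big(1+\frac d2-\frac\gamma2\sum\alpha_{j}\Big)_{+}^{2}\\
&\leq\int_{\R_{\geq0}^{d}}\Big(T-\frac\gamma2\sum y_{j}\Big)_{+}^{2}dy=\Big(\frac2\gamma\Big)^{d}\frac{2\,T^{d+2}}{(d+2)!}.\qedhere
\end{align*}
\end{proof}

The main step is the following proposition.

\begin{prop}\label{key}
For every rational $\gamma\in(0,1)$ there is $c\in\{0,\dots,d\}$ such that:
\begin{itemize}
\item[(a)] $Q(\gamma')\leq(\gamma/\gamma')^{c}\,Q(\gamma)$ for all $0<\gamma'<\gamma$;
\item[(b)] if $c\geq1$, there are a point $x\in Y\setminus\Sigma$, a basis $s$, and rational numbers $q_{i}\geq0$ with $\sum q_{i}=\gamma$, such that $(Y,\sum q_{i}\dv(s_{i}))$ is log canonical at $x$ and has a log canonical center of codimension $c$ through $x$.
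\end{itemize}
\end{prop}

Its proof uses two results from complex analysis. For a weight $\phi$ on a ball $B\subset\C^{d}$, the Bergman kernel at $z\in B$ is the supremum of $|f(z)|^{2}$ over the holomorphic functions $f$ with $\int_{B}|f|^{2}e^{-\phi}\leq1$.

\begin{thm}[Berndtsson, Theorem 1.1 in \cite{Ber}]\label{Berndtsson}
Let $\phi(\zeta,z)$ be a continuous plurisubharmonic function on $\C\times B$. For each $z\in B$, the logarithm of the Bergman kernel of $\phi(\zeta,\cdot)$ at $z$ is subharmonic in $\zeta$.
\end{thm}

\begin{thm}[Demailly-Koll\'ar, Theorem 0.2 in \cite{DK}]\label{DK}
Let $\psi_{j}\rightarrow\psi$ in $L^{1}_{loc}$ be plurisubharmonic functions on a complex manifold, and let $S$ be a compact subset. If $e^{-(1+\delta)\psi}$ is integrable near $S$ for some $\delta>0$, then $e^{-\psi_{j}}\rightarrow e^{-\psi}$ in $L^{1}$ on a neighborhood of $S$.
\end{thm}

We first express admissibility analytically. For $u\in\R^{N}_{\geq0}$, consider the plurisubharmonic function on $Y\times\C$ given by
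\[
\psi_{s,u}(z,t)=\gamma\log\sum|t|^{2u_{i}}|s_{i}(z)|^{2}+(1-\gamma)\log|t|^{2}.
\]

\begin{lem}\label{integrable}
Let $u\in\R^{N}_{\geq0}$.
\begin{itemize}
\item[(a)] If $u$ is not $\gamma$-admissible for $(x,s)$, then $e^{-(1+\delta)(\psi_{s,u}+\delta\log|t|^{2})}$ is integrable near $(x,0)$ for all small $\delta\geq0$.
\item[(b)] If \eqref{admissible} holds for a valuation $w$ which is monomial, with weights $b_{j}\geq0$, in some holomorphic coordinates at $x$, where $A(w)=\sum b_{j}$, then $u$ is $\gamma$-admissible for $(x,s)$.
\end{itemize}
\end{lem}

\begin{proof}
On a log resolution the $s_{i}$ are locally monomials times units. So $e^{-\psi_{s,u}}$ is integrable near $(x,0)$ if and only if
\[
\gamma\min_{i}\big(w(s_{i})+bu_{i}\big)+(1-\gamma)b<A(w)+b
\]
for all $(w,b)\neq(0,0)$, where $b\geq0$ and $w$ is monomial at a point over $x$. For $b=0$ this holds because some $s_{i}$ does not vanish at $x$. For $b=1$ it says that \eqref{admissible} fails. By homogeneity and compactness, these strict inequalities survive a small change of the exponents. This proves (a).

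In (b), fix a small $\eta>0$. On the set $\{|z_{j}|\leq\eta|t|^{b_{j}}\}$, the function $e^{-\psi_{s,u}}$ is at least a positive constant times $|t|^{-2A(w)-2}$. Its integral in $z$ is then at least a positive constant times $|t|^{-2}$. So $e^{-\psi_{s,u}}$ is not integrable near $(x,0)$, and (a) applies.
\end{proof}

Fix a coordinate ball $B$ with compact closure in a coordinate chart of $Y_{0}$. For a Hermitian norm $h$ on $V$ with orthonormal basis $(e_{i})$, put
\[
\phi_{h}=\gamma\log\sum|e_{i}|^{2},
\]
and let $\cK(h,z)$ be the Bergman kernel of $\phi_{h}$ on $B$.

Any two norms $h,h'$ have orthonormal bases of the form $(e_{i})$ and $(\exp(m_{i})e_{i})$, with $m\in\R^{N}$. Their distance is $\dist(h,h')=\|m\|$, and the norms with orthonormal bases $(\exp(\theta m_{i})e_{i})$ form the geodesic joining them. Apply Theorem \ref{Berndtsson} to $\gamma\log\sum|\exp(\zeta m_{i})e_{i}|^{2}$, which depends only on the real part of $\zeta$. We find that
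\begin{equation}\label{convex}
\log\cK(\cdot,z)\ \text{ is convex along geodesics.}
\end{equation}
The space of norms is a symmetric space of non-positive curvature. Hence, if $h''$ is the midpoint of $h$ and $h'$, and $h_{*}$ is a fixed reference norm, then
\begin{equation}\label{cat}
\dist(h_{*},h'')^{2}\leq\tfrac12\dist(h_{*},h)^{2}+\tfrac12\dist(h_{*},h')^{2}-\tfrac14\dist(h,h')^{2}.
\end{equation}
For $0<t<1$, let $h_{t}(s,u)$ be the norm with orthonormal basis $(t^{u_{i}}s_{i})$. Locally uniformly in $s$, we have
\begin{equation}\label{distance}
\dist(h_{*},h_{t}(s,u))=\|u\|\,|\log t|+O(1).
\end{equation}

The next two lemmas characterize $Q(\gamma)$ in terms of Bergman kernels. Given a valuation $w$ at $x\in B$, take $\pi$, $y_{j}$ and $b_{j}$ as at the beginning of the section. Rescale the $y_{j}$ so that the closed unit polydisc lies in the chart and maps into $B$. Put
\[
U_{t}=\{|y_{j}|\leq t^{b_{j}}\text{ for all }j\}.
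\]

\begin{lem}\label{upper}
If $u\in\R^{N}$ and $w$ satisfy \eqref{admissible}, there is a constant $C$ such that
\[
\cK(h_{t}(s,u),z)\leq Ct^{2\gamma}\qquad\text{for all }0<t<1,\quad z\in\pi(\tfrac12U_{t}).
\]
In particular, this holds for $z=x$.
\end{lem}

\begin{proof}
We write $C$ for constants independent of $t$, and $\phi$ for the weight of $h_{t}(s,u)$. On $\pi(U_{t})$ we have $t^{u_{i}}|s_{i}|\leq Ct^{1+A(w)/\gamma}$, and so $e^{\phi}\leq Ct^{2\gamma+2A(w)}$. Let $f$ be holomorphic on $B$. Rescaling $U_{t}$ to the unit polydisc, the Cauchy estimates give
\[
\sup_{\frac12U_{t}}|f\circ\pi|^{2}\leq Ct^{-2A(w)}\int_{U_{t}}|f\circ\pi|^{2}\prod|y_{j}|^{2k_{j}}\leq Ct^{2\gamma}\int_{B}|f|^{2}e^{-\phi}.\qedhere
\]
\end{proof}

\begin{lem}\label{lower}
Let $h_{t}$ be norms on $V$ and let $z_{t}\in B$, with $\cK(h_{t},z_{t})\leq Ct^{2\gamma}$ for $0<t<1$. Then
\[
\liminf_{t\rightarrow0}\frac{\dist(h_{*},h_{t})^{2}}{|\log t|^{2}}\geq Q(\gamma).
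\]
\end{lem}

\begin{proof}
Testing with $f=1$ gives $\int_{B}e^{-\phi_{h_{t}}}\geq C^{-1}t^{-2\gamma}$. Suppose that the ratio tends to a limit smaller than $Q(\gamma)$ along a sequence $t_{j}\rightarrow0$. Write $h_{t_{j}}=h_{t_{j}}(s^{j},u^{j})$, where $s^{j}$ is $h_{*}$-orthonormal. Replace the negative entries of $u^{j}$ by zero. This does not increase $\|u^{j}\|$ and does not decrease the integral. After passing to a subsequence, $(s^{j},u^{j})\rightarrow(s,u)$, with $u\geq0$ and $\|u\|^{2}<Q(\gamma)$.

Thus $u$ is not $\gamma$-admissible for $(x,s)$ at any point $x\in\bar{B}$. By Lemma \ref{integrable}(a) and Theorem \ref{DK}, there are $\delta,\eta>0$ such that the integrals of $|t|^{-2\delta}e^{-\psi_{s^{j},u^{j}}}$ over $B\times\{|t|<\eta\}$ are bounded for $j\gg0$. On the other hand, $\psi_{s^{j},u^{j}}$ increases with $|t|$. So the integral over $B\times\{|t|<t_{j}\}$ is at least a positive constant times
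\[
t_{j}^{2}\cdot t_{j}^{-2\delta}\cdot t_{j}^{-2(1-\gamma)}\cdot t_{j}^{-2\gamma}=t_{j}^{-2\delta}.
\]
This tends to infinity, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
\emph{Step 1: a family of minimizers.} The $\gamma$-admissible vectors form a finite union of rational polyhedra. So $Q(\gamma)=\|u\|^{2}$ for a rational vector $u$ of the form
\[
u_{i}=T-\lambda_{i},\qquad T=1+r/\gamma,
\]
where $(\lambda,r)$ is a rational point of one of the sets $\cC$ occurring over $Y_{0}$. By minimality, $u\geq0$. By Lemma \ref{generic}, we can choose $B$ and a holomorphic family of bases $s^{z}$, defined near $\bar{B}$, with $(\lambda,r)\in\cC(z,s^{z})$ for all $z$.

Define holomorphic $1$-forms $\omega_{ij}$ by differentiating the $V$-valued functions $z\mapsto s_{i}^{z}$:
\[
d\,s_{i}^{z}=\sum_{j}\omega_{ij}\,s_{j}^{z}.
\]
For $a\geq0$, let $\Theta_{a}$ be the common kernel of the forms $\omega_{ij}$ with $\lambda_{i}-\lambda_{j}>a$. This is an increasing filtration of the tangent bundle with finitely many steps.

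The functions $z\mapsto t^{-2\gamma}\cK(h_{t}(s^{z},u),z)$ are lower semicontinuous, being suprema of continuous functions. By Lemma \ref{upper}, at each $z$ they are bounded independently of $t$. By Baire's theorem, there are a ball $\Omega\subset B$ and a constant $C$ such that
\begin{equation}\label{uniform}
\cK(h_{t}(s^{z},u),z)\leq Ct^{2\gamma}\qquad\text{for all }z\in\Omega,\quad 0<t<1.
\end{equation}
After shrinking $\Omega$, the $\Theta_{a}$ have constant rank. We can then find a holomorphic frame $\xi_{1},\dots,\xi_{d}$ on $\Omega$ and weights $a_{1},\dots,a_{d}\geq0$ such that $\Theta_{a}$ is spanned by the $\xi_{k}$ with $a_{k}\leq a$.

Fix $x\in\Omega\setminus\Sigma$ and put $s=s^{x}$. Since $(\lambda,r)$ is rational, there is a valuation $w$ at $x$ with rational weights such that $w(s_{i})\geq\lambda_{i}$ and $A(w)\leq r$. If $w$ is trivial, then all $u_{i}\geq1$. In this case $Q(\gamma)=N$, and the proposition holds with $c=0$. Otherwise $w=b\ord_{E}$, where $b>0$ and $E$ is a prime divisor on a model $\pi:\tilde{Y}\rightarrow Y$ with $x\in\pi(E)$. We let $c$ be the codimension of $\pi(E)$.

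\emph{Step 2: proof of (b).} Let $u'$ be any $\gamma$-admissible vector for $(x,s)$, and let $0\leq\theta\leq1$. By Lemma \ref{upper} and \eqref{convex},
\[
\cK\big(h_{t}(s,(1-\theta)u+\theta u'),x\big)=O(t^{2\gamma}).
\]
Lemma \ref{lower} and \eqref{distance} give $\|(1-\theta)u+\theta u'\|\geq\|u\|$. Differentiating at $\theta=0$, we get $\sum u_{i}u_{i}'\geq\|u\|^{2}$. Hence every valuation $w'$ at $x$ satisfies
\[
\sum u_{i}+\ell(w')\geq\|u\|^{2},\qquad\text{where }\ \ell(w')=\sum u_{i}\Big(\frac{A(w')}{\gamma}-w'(s_{i})\Big).
\]
Replacing $w'$ by large multiples shows that $\ell(w')\geq0$. The trivial valuation shows that $\sum u_{i}\geq\|u\|^{2}$. Multiplying \eqref{admissible} for $w$ by $u_{i}\geq0$ and summing gives $\|u\|^{2}\geq\sum u_{i}+\ell(w)$. Therefore $\ell(w)=0$.

Some $s_{i}$ does not vanish at $x$, so $u\neq0$. Put $q_{i}=\gamma u_{i}/\sum u_{j}$. We have shown that $(Y,\sum q_{i}\dv(s_{i}))$ is log canonical at $x$ and that $E$ is a log canonical place. This proves (b).

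\emph{Step 3: the minimizer varies slowly.} Write $s_{i}^{z}=\sum_{j}g_{ij}(z)s_{j}$. Take coordinates on $\tilde{Y}$ as in Lemma \ref{upper}, with $E=\{y_{1}=0\}$ and with the unit polydisc mapping into $\Omega$. We claim that
\begin{equation}\label{slow}
w(g_{ij})\geq\lambda_{i}-\lambda_{j},\qquad w\big((g^{-1})_{ij}\big)\geq\lambda_{i}-\lambda_{j},
\end{equation}
where $w$ is computed as $b$ times the order in $y_{1}$.

Fix $y_{2},\dots,y_{d}$ of modulus at most $1/2$. Put $z_{t}=\pi(t^{b}/2,y_{2},\dots,y_{d})$, and
\[
h_{t}=h_{t}(s,u),\qquad h_{t}'=h_{t}(s^{z_{t}},u).
\]
At the point $z_{t}$, the Bergman kernel of $h_{t}$ is $O(t^{2\gamma})$ by Lemma \ref{upper}, and so is that of $h_{t}'$ by \eqref{uniform}. By \eqref{convex}, the same holds for their midpoint $h_{t}''$. Lemma \ref{lower} now gives
\[
\dist(h_{*},h_{t}'')^{2}\geq\big(\|u\|^{2}-o(1)\big)|\log t|^{2}.
\]
Comparing with \eqref{cat} and \eqref{distance}, we conclude that $\dist(h_{t},h_{t}')=o(|\log t|)$.

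The matrix relating the orthonormal bases of $h_{t}'$ and $h_{t}$ has entries $t^{u_{i}-u_{j}}g_{ij}(z_{t})$. These entries, and those of the inverse matrix, are therefore at most $t^{-o(1)}$ in modulus. Since $u_{j}-u_{i}=\lambda_{i}-\lambda_{j}$ and $y_{2},\dots,y_{d}$ are arbitrary, \eqref{slow} follows.

\emph{Step 4: bounds on the weights.} We claim that
\begin{equation}\label{weights}
\sum a_{k}\leq r,\qquad\#\{k\mid a_{k}>0\}\leq c.
\end{equation}
We have $\omega=dg\cdot g^{-1}$. By \eqref{slow}, the coefficients of $\pi^{*}\omega_{ij}$ in the logarithmic coframe $dy_{1}/y_{1},dy_{2},\dots,dy_{d}$ vanish along $E$ to order at least $(\lambda_{i}-\lambda_{j})/b$.

By the definition of the filtration $\Theta_{a}$, for each $k$ with $a_{k}>0$ we can select a form $\omega_{k}$ among the $\omega_{ij}$ with $\lambda_{i}-\lambda_{j}=a_{k}$, so that the selected forms are linearly independent at $x$. Complete them to a holomorphic coframe near $x$, and pull back the wedge product of this coframe. In the logarithmic coframe, it vanishes along $E$ to order exactly $A(E)$, and to order at least $\sum a_{k}/b$. Hence $\sum a_{k}\leq A(w)\leq r$.

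Moreover, each selected $\omega_{k}$ pulls back to zero on $E$. The differential of $\pi|_{E}$ has generic rank $d-c$, and these forms are independent near $x$. So there are at most $c$ of them.

\emph{Step 5: a monomial valuation.} Let $\ev:\Omega\rightarrow V^{*}$ be the evaluation map. For $\beta\in\R$, let $\cM_{\beta}\subset V^{*}\otimes\cO_{\Omega}$ be the annihilator of the $s_{i}^{z}$ with $\lambda_{i}>\beta$. A vector field $\xi$ lies in $\Theta_{a}$ if and only if $\xi\cM_{\beta}\subset\cM_{\beta+a}$ for all $\beta$. It follows that
\begin{equation}\label{bracket}
[\Theta_{a},\Theta_{a'}]\subset\Theta_{a+a'}.
\end{equation}
If $\lambda_{i}>0$, then the function $s_{i}^{z}$ vanishes at $z$, because $(\lambda,r)\in\cC(z,s^{z})$. Thus $\ev\in\cM_{0}$. Writing $\xi^{\alpha}=\xi_{1}^{\alpha_{1}}\cdots\xi_{d}^{\alpha_{d}}$ and $a\cdot\alpha=\sum a_{k}\alpha_{k}$, we obtain
\begin{equation}\label{filtered}
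\xi^{\alpha}\ev\in\cM_{a\cdot\alpha}.
\end{equation}

Order $\N^{d}$ first by $a\cdot\alpha$, then by total degree, and then lexicographically. This is a well-ordering compatible with addition. Let $S$ be the set of $\alpha$ such that $\xi^{\alpha}\ev$ is not a linear combination, with meromorphic coefficients, of the $\xi^{\alpha'}\ev$ with $\alpha'<\alpha$. An element of $V$ is determined by its derivatives at a point. So $S$ has $N$ elements, and at a general point $x'\in\Omega$ the vectors $\xi^{\alpha}\ev(x')$, $\alpha\in S$, form a basis of $V^{*}$.

By \eqref{bracket}, the operator $\xi_{k}\xi^{\alpha}-\xi^{\alpha+e_{k}}$ is a holomorphic combination of operators $\xi^{\alpha'}$ whose weight is at most $a\cdot\alpha+a_{k}$ and whose degree is smaller than that of $\alpha+e_{k}$. Here $e_{k}$ is the $k$-th unit vector. All these $\alpha'$ precede $\alpha+e_{k}$. Applying $\xi_{k}$ to a linear relation, we see that $\alpha\notin S$ implies $\alpha+e_{k}\notin S$. In other words, $S$ is closed under decreasing a coordinate.

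For $\theta>0$, define
\[
\Phi(\theta)=\sum_{\alpha\in S}(T-\theta\,a\cdot\alpha)_{+}^{2}.
\]
By \eqref{filtered}, for every $\beta$ the number of $\alpha\in S$ with $a\cdot\alpha\leq\beta$ is at most the number of $i$ with $\lambda_{i}\leq\beta$. Hence
\begin{equation}\label{one}
\Phi(1)\leq\sum(T-\lambda_{i})^{2}=Q(\gamma).
\end{equation}

Now let $\theta=\gamma'/\gamma$. Let $(f_{\alpha})_{\alpha\in S}$ be the basis of $V$ dual to $(\xi^{\alpha}\ev(x'))_{\alpha\in S}$. Each $\xi^{\alpha'}\ev$ is a combination of the $\xi^{\alpha}\ev$ with $\alpha\in S$ and $\alpha\leq\alpha'$. By Cramer's rule, the coefficients are holomorphic at $x'$. So $(\xi^{\alpha'}f_{\alpha})(x')=0$ for all $\alpha'<\alpha$.

The flows of the $\xi_{k}$ define holomorphic coordinates at $x'$ by
\[
(z_{1},\dots,z_{d})\longmapsto\exp(z_{d}\xi_{d})\circ\dots\circ\exp(z_{1}\xi_{1})(x').
\]
In these coordinates, $\partial^{\alpha}f(0)=(\xi^{\alpha}f)(x')$. The monomial valuation $w'$ with weights $\theta a_{k}$ therefore satisfies $w'(f_{\alpha})\geq\theta\,a\cdot\alpha$. By \eqref{weights}, we also have $1+A(w')/\gamma'\leq T$. By Lemma \ref{integrable}(b), the vector with entries $(T-\theta\,a\cdot\alpha)_{+}$ is $\gamma'$-admissible for $(x',f)$. Hence
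\begin{equation}\label{two}
Q(\gamma')\leq\Phi(\gamma'/\gamma).
\end{equation}

\emph{Step 6: proof of (a).} If $\varphi\geq0$ is convex and differentiable, then for every integer $J\geq0$,
\[
-\sum_{j=0}^{J}j\varphi'(j)\leq\sum_{j=1}^{J}j\big(\varphi(j-1)-\varphi(j)\big)\leq\sum_{j=0}^{J}\varphi(j).
\]
A line parallel to the $k$-th axis meets $S$, if at all, in a segment $0\leq\alpha_{k}\leq J$. Applying the inequality to $(T-\theta\,a\cdot\alpha)_{+}^{2}$ on each such segment gives
\[
\sum_{\alpha\in S}2\theta a_{k}\alpha_{k}\,(T-\theta\,a\cdot\alpha)_{+}\leq\Phi(\theta).
\]
Sum over the indices $k$ with $a_{k}>0$. By \eqref{weights} there are at most $c$ of them, so $-\theta\Phi'(\theta)\leq c\,\Phi(\theta)$. Thus $\theta^{c}\Phi(\theta)$ is non-decreasing. Together with \eqref{one} and \eqref{two}, this proves (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{third}]
Suppose that the conclusion fails. Let $c_{j}$ be the integer given by Proposition \ref{key} for $\gamma=\gamma_{j}$. If $c_{j}\geq j$, then part (b) gives a center of codimension $c_{j}$ with $\sum q_{i}=\gamma_{j}\leq\gamma_{c_{j}}$, which we have excluded. So $c_{j}\leq j-1$ for all $j$.

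For $j=1$, part (a) and Lemma \ref{bounds} give $N\leq Q(\gamma_{1})$. For $j\geq2$, part (a) gives
\[
Q(\gamma_{j-1})\leq\Big(\frac{\gamma_{j}}{\gamma_{j-1}}\Big)^{j-1}Q(\gamma_{j}).
\]
Combining these inequalities with Lemma \ref{bounds}, we obtain
\[
\gamma_{1}\cdots\gamma_{d}\,N\leq\gamma_{d}^{d}\,Q(\gamma_{d})\leq C_{d}(1+\gamma_{d})^{d+2}.
\]
This contradicts the hypothesis.
\end{proof}

%%%%%%%%%%%%%%%%%%%%

\end{document}
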